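\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Om}{\Omega}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\T}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\e}{\varepsilon}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dpr}{\mathcal D'}

\title[Exact solutions without oscillations]{Divergence free matrix fields with finitely many values: exact solutions without oscillations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $n\ge2$ there are $m\ge n$ and a finite set $K\subset\M^{m\times n}$, with $\rank(A-A')=n$ for all distinct $A,A'\in K$, such that the problem
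\[
\Div B=0\quad\text{in }\dpr(\Om,\R^m),\qquad B(x)\in K\quad\text{a.e. in }\Om
\]
has a non-constant solution although $K$ supports no oscillations: every bounded sequence of approximate solutions is strongly precompact. For $n=2$ we obtain a non-affine Lipschitz map whose gradient takes finitely many values, and these values form a polyconvex set. By a theorem of B.~Kirchheim and L.~Sz\'ekelyhidi, no such set exists in $\M^{2\times2}$.

We also prove that this piecewise affine map minimizes a real analytic, strongly polyconvex functional.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A.~Garroni and V.~Nesi \cite{GN} asked which finite sets of matrices can be the range of a matrix field with divergence free rows, in analogy with the corresponding question for gradients. The question has an exact and an approximate form, and this paper is about the relation between the two. Let $K\subset\M^{m\times n}$ be a finite set of real $m\times n$ matrices, and let $\Om\subset\R^n$ be bounded, open and connected.

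\smallskip\noindent
{\it Definition 1.} An exact solution is a non-constant $B\in L^\infty(\Om,\M^{m\times n})$ such that
\begin{equation}\label{pb1}
\Div B=0\quad\text{in }\dpr(\Om,\R^m),\qquad B(x)\in K\quad\text{a.e. in }\Om .
\end{equation}
If there is none, $K$ is called rigid for exact solutions.

\smallskip\noindent
{\it Definition 2.} The set $K$ supports no oscillations if every sequence $\{B_h\}$ which is bounded in $L^\infty(\Om,\M^{m\times n})$ and satisfies
\begin{equation}\label{pb2}
\Div B_h\to0\quad\text{in }W^{-1,2}(\Om,\R^m),\qquad \dist(B_h,K)\to0\quad\text{in measure}
\end{equation}
has a subsequence converging in measure.

\smallskip\noindent
Rigidity for approximate solutions, as studied in \cite{GN,PP}, asks that these subsequences converge to a single matrix. It amounts to requiring both of the properties just defined.

We first recall what happens for the inclusion $Du\in K$, when no two elements of $K$ differ by a matrix of rank one. With two or three matrices both properties hold \cite{BJ1,Sv}. With four matrices there are no exact solutions \cite{CK}, but there may be oscillations \cite{Ta}. Finite sets with exact solutions were found by Kirchheim \cite{K1}, and five matrices suffice (Kirchheim and Preiss, see \cite{K2}, and also \cite{FS}). All these solutions are obtained by convex integration or by its Baire category counterpart \cite{MS,K2}. These methods start from oscillations supported by $K$ and correct them until they become exact. For $2\times2$ matrices, oscillations are indeed necessary.

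\begin{theorem}\label{teoks}{\rm (B. Kirchheim, L. Sz\'ekelyhidi, \cite{KS})}.
Let $\Om\subset\R^2$ be bounded, open and connected, and let $u:\Om\to\R^2$ be Lipschitz. Then the rank-one convex hull of the essential range of $Du$ is connected.
\end{theorem}

\noindent
A finite set which supports no oscillations is its own rank-one convex hull. In $\M^{2\times2}$ it is therefore rigid for exact solutions. Together with \cite{FaS}, this reduces rigidity for approximate solutions in $\M^{2\times2}$ to the absence of rank-one connections and of Tartar's four point configurations.

\begin{remark}{\rm
For $n=2$, rotating every row by a right angle turns gradients into divergence free fields, and locally the converse holds. The two problems are then equivalent.}
\end{remark}

For the divergence in dimension $n\ge3$, the pairs which can be laminated are those with $\rank(A-A')<n$. If all differences have rank $n$, two matrices have both properties, while three matrices may support oscillations \cite{GN}. These oscillations cannot be made exact.

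\begin{theorem}{\rm (M. Palombaro, M. Ponsiglione, \cite{PP})}.
Any three matrices in $\M^{m\times n}$ whose differences have rank $n$ form a set which is rigid for exact solutions.
\end{theorem}

\noindent
The hulls of three matrices in dimension three are computed in \cite{PS}. For general differential operators two incompatible states are rigid \cite{DPR}, and four need not be \cite{ST}. The counterexample in \cite{ST} again comes from convex integration.

Thus oscillations do not imply the existence of exact solutions. The opposite implication holds for every finite set for which, to our knowledge, the answer is known. If it were true in general, rigidity for approximate solutions could always be decided by studying oscillations alone, that is, by compensated compactness and quasiconvex hulls. Our main result is that it is false in every dimension.

\begin{theorem}\label{main}
For every $n\ge2$ there are $m\ge n$ and a finite set $K\subset\M^{m\times n}$, with $\rank(A-A')=n$ for all distinct $A,A'\in K$, such that on every bounded connected open set $\Om\subset\R^n$ the set $K$ supports no oscillations and yet \eqref{pb1} has an exact solution.
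\end{theorem}

This follows from a more precise statement on gradients in the plane. For $X\in\M^{m\times2}$, let $M(X)$ be the list of the $2\times2$ minors of $X$. A probability measure $\nu$ \emph{commutes with the minors} if $\int M(X)\,d\nu=M(\int X\,d\nu)$. The singular set $\Sigma_u$ of a map $u$ consists of the points having no neighborhood in which $u$ is of class $C^1$.

\begin{theorem}\label{grad}
There is an integer $m$ with the following property. For every $\delta>0$ there are a finite set $K\subset\M^{m\times2}$, an open disc $D\subset\R^2$ and a Lipschitz map $u:D\to\R^m$ such that
\begin{enumerate}
\item[(a)] $Du\in K$ a.e., $u$ is affine on each of countably many disjoint triangles which cover almost all of $D$, and $\Sigma_u$ has Hausdorff dimension larger than $2-\delta$;
\item[(b)] the only probability measures on $K$ which commute with the minors are the Dirac masses;
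\item[(c)] for every $A\in K$ there is a linear combination $\omega_A$ of the $2\times2$ minors such that $\omega_A(A'-A)>0$ for all $A'\in K\setminus\{A\}$.
\end{enumerate}
\end{theorem}

\noindent
By (b), the polyconvex, quasiconvex and rank-one convex hulls of $K$ are all equal to $K$. In particular $K$ contains no $T_N$ configuration, and every solution of $Du\in K$ which is periodic up to an affine map, or has affine boundary values, is affine. So $u$ is out of reach of convex integration. In the language of \cite{BJ2}, the points of $K$ are homogeneously incompatible but not incompatible. The integer $m$ and the number of matrices are very large, and we have not tried to reduce them. Theorem \ref{teoks} shows that $m\ge3$, and we do not know whether $m=3$ is possible.

The closest earlier construction is that of Iwaniec, Verchota and Vogel \cite{IVV}. They showed that two sets of gradients can meet along a flat interface without any rank-one connection, through a cascade of finer and finer oscillations. We borrow the idea that such a cascade can keep a null Lagrangian positive. Their sets of gradients are infinite. With a finite set, every value of the gradient has interfaces of its own, and each of these must be resolved by the same finite list of values.

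The finiteness of $K$ also has a consequence for regularity theory.

\begin{theorem}\label{mini}
Let $m$ be as in Theorem \ref{grad}, and let $n\ge2$ and $\delta>0$. There is a real analytic function $W:\M^{m\times n}\to[0,\infty)$, with $D^2W$ bounded and $W(X)-\frac12|X|^2$ polyconvex, such that $\int W(Dv)\,dx$ has a Lipschitz global minimizer whose gradient takes finitely many values and whose singular set has Hausdorff dimension larger than $n-\delta$.
\end{theorem}

\noindent
Minimizers of such functionals are smooth outside a closed null set \cite{Ev}, whose dimension is smaller than $n$ \cite{KM,DKMS}. Guerra and Tione \cite{GT} recently constructed a singular minimizer in the plane, with values in $\R^6$, for a smooth strongly polyconvex integrand. Their target dimension is much smaller than ours. What is specific to Theorem \ref{mini} is that the integrand is analytic and that the minimizer is piecewise affine with finitely many gradients.

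\medskip
The paper is organized as follows.

In Section \ref{prel} we build a packing of the square by disjoint thin triangles, which we call holes, and we study the Lipschitz maps which are affine on every hole. Lemma \ref{super} superposes infinitely many local modifications while keeping the number of gradients finite. Lemma \ref{flow} produces local maps whose Jacobians have a positive sum.

In Section \ref{mr} we prove Theorems \ref{grad} and \ref{main}.

The last section turns to minimizers and contains the proof of Theorem \ref{mini}.

\section{Preliminaries}\label{prel}

We write $|E|$ for the Lebesgue measure of $E$ and $I$ for the identity matrix. The construction depends on three parameters, chosen in this order: a small $\lambda>0$, a small $\e$ which is a power of $1/2$, and a large $L$. The symbol $C_0$ denotes absolute constants. The positive constants $c$ and $C$ may depend on $\lambda$ and $\e$, but not on $L$ or on the index $k$ below.

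We define open sets $R_0\supset R_1\supset\cdots$, starting from $R_0=(0,1)^2$. Suppose that $R_{k-1}$ is given. The objects we now introduce are said to be of \emph{generation} $k$.

\smallskip\noindent
{\it Triangles.} Let $(\xi_k,\eta_k)=(x_1,x_2)$ if $k$ is odd and $(\xi_k,\eta_k)=(x_2,x_1)$ if $k$ is even. The words left, right and horizontal refer to $\xi_k$, and $\eta_k$ is the height. Define coordinates $(s_k,t_k)$ by
\[
\xi_k=\e s_k,\qquad \eta_k=s_k+2t_k .
\]
The reason for alternating the axes is the identity
\begin{equation}\label{swap}
\eta_k=\e s_{k+1}.
\end{equation}
Working in the coordinates $(s_k,t_k)$, take the maximal closed dyadic squares whose distance from $\R^2\setminus R_{k-1}$ is at least $L$ times their side. These Whitney squares tile $R_{k-1}$. A square of side $\ell$ has distance between $L\ell$ and $(2L+2)\ell$ from the complement. Hence all squares within distance $L\ell/10$ of it have side $\ell/2$, $\ell$ or $2\ell$.

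Join the center of each square to all the corners of squares which lie on its boundary. This gives a locally finite triangulation $\T_k$ of $R_{k-1}$ by closed triangles. For a vertex $P$, an edge $e$ or a triangle $\tau$, let $\ell_P$, $\ell_e$ or $\ell_\tau$ be the smallest side of a square containing it. In the coordinates $(s_k,t_k)$ the edges have directions $(1,0)$, $(0,1)$ and $(1,\pm1)$. Therefore
\begin{equation}\label{height}
\eta_k(P)\in\tfrac12\ell_P\Z,\qquad |\eta_k(P)-\eta_k(P')|\ge\tfrac12\ell_e\quad\text{if }e=PP'.
\end{equation}
In particular no edge is horizontal.

\smallskip\noindent
{\it Clusters and colors.} Let $\cN_1(E)$ be the union of the triangles of $\T_k$ which meet $E$, and let $\cN_{j+1}(E)=\cN_1(\cN_j(E))$. Let $Z(\tau)$ be the union of $\cN_3(\tau)$ and of the bounded components of its complement. This set lies in the convex hull of $\cN_3(\tau)$. So it is a union of triangles, and $Z(\tau)\subset\cN_r(\tau)$ for an absolute constant $r$. We take $L$ so large that the squares meeting $\cN_{3r}(\tau)$ have sides between $\ell_\tau/2$ and $2\ell_\tau$.

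A \emph{cluster} is a connected union of triangles contained in some $\cN_{r+1}(\tau)$. Any two vertices of a cluster satisfy $\ell_P\le4\ell_{P'}$. We color the triangles so that distinct triangles of $\T_k$ with the same color have disjoint neighborhoods $\cN_{r+1}$. A greedy coloring does this with an absolute number of colors, and we use the same list of colors for all $k$.

\smallskip\noindent
{\it Holes and ribbons.} We now pull the triangles apart horizontally. Among the triangles with vertex $P$, one contains the points immediately to the left of $P$, one contains those immediately to the right, and each of the others lies above or below $P$. Attach to them distinct numbers $\vartheta(P,\tau)\in[-1,1]$, depending only on the shape of this family of triangles. We require that these numbers be $-1$ and $1$ for the first two triangles, and that they increase from left to right among the upper triangles and among the lower ones. Let $P_\tau$ be the point obtained by adding $\lambda\e\ell_P\vartheta(P,\tau)$ to the coordinate $\xi_k$ of $P$. Let $I_P$ be the horizontal segment spanned by the points $P_\tau$.

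The \emph{hole} $H_\tau$ is the closed triangle with vertices $P_\tau$, where $P$ runs over the vertices of $\tau$. If $e=PP'$ is the common edge of $\tau$ and $\tau'$, the \emph{ribbon} $\rho_e$ is the closed trapezoid with vertices $P_\tau$, $P_{\tau'}$, $P'_\tau$, $P'_{\tau'}$. Its bases lie in $I_P$ and $I_{P'}$, and its other two sides are sides of holes.

In the coordinates $(s_k,t_k)$ this picture does not depend on $\e$. The affine map from $\tau$ onto $H_\tau$ preserves heights, and in these coordinates its differential is within $C_0\lambda$ of the identity. On each horizontal line we have replaced every point lying on an edge by a short interval, without changing the order. Hence, for small $\lambda$, the holes are pairwise disjoint, and holes and ribbons form a locally finite tiling of $R_{k-1}$. We fix $\lambda$ so small that, in addition,
\begin{equation}\label{areas}
\tfrac12|\tau|\le|H_\tau|\le\tfrac32|\tau|,\qquad |E_\tau|\le\tfrac14|H_\tau|,\quad\text{where }E_\tau:=\bigcup_{e\subset\cN_{2r+1}(\tau)}\rho_e .
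\end{equation}
We set
\[
R_k:=R_{k-1}\setminus\bigcup_{\tau\in\T_k}H_\tau .
\]
This set is open and $|R_k|\le\frac12|R_{k-1}|$. So the holes of all generations are pairwise disjoint and cover almost all of $R_0$.

The components of $R_k\setminus\bigcup_PI_P$ are the interiors of the ribbons. The bases of the ribbons divide $I_P$ once from above and once from below, with different division points. Hence any two ribbons meeting $I_P$ can be joined by a path in $R_k$ which stays in ribbons meeting $I_P$.

Let $\pi_k:R_{k-1}\to R_{k-1}$ be the continuous map which preserves heights, sends $H_\tau$ affinely onto $\tau$, and sends $\rho_e$ onto $e$. It collapses $I_P$ to $P$.

For each parity of $k$, the part of the picture coming from $\cN_{2r+2}(\tau)$ has only finitely many shapes, up to translations and dilations by powers of $2$. This is the source of all the uniform constants below. For instance, there is $c_1>0$, independent of $L$, such that the $c_1\ell_\tau$-neighborhoods $U_\tau$ of the holes $H_\tau$, $\tau\in\T_k$, are pairwise disjoint and satisfy $U_\tau\subset\pi_k^{-1}(\cN_1(\tau))$.

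\begin{lemma}\label{geo}
Let $L$ be large. Every $\sigma\in\T_{k+1}$ lies in a ribbon $\rho_e$ of generation $k$, and $\ell_\sigma\le C\ell_e/L$. A cluster of $\T_{k+1}$ meets at most one of the segments $I_P$ of generation $k$, and if it meets one it has a vertex on it.
\end{lemma}

\begin{proof}
Every point of $\rho_e$ is within distance $C\ell_e$ of a hole. So a square of generation $k+1$ which meets $\rho_e$ has side $\ell\le C\ell_e/L$. If it meets $I_P$, then $\e\ell$ divides $\ell_P/2$, both being powers of $2$. By \eqref{swap} and \eqref{height}, the line containing $I_P$ belongs to the dyadic grid of this square and does not enter its interior. Hence the square lies in one ribbon.

The segment $I_P$ has distance at least $c\ell_P$ from the other segments, while a cluster meeting it has diameter at most $C\ell_P/L$. So the cluster meets no other segment. Finally, a triangle meeting $I_P$ intersects the line of $I_P$ in a vertex or in an edge. This intersection lies in $I_P$, because the endpoints of $I_P$ are not in $R_k$.
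\end{proof}

We call a map $v$ with values in $\R^d$ \emph{$k$-integral} if on $R_{k-1}$ it is continuous, is affine on every triangle of $\T_k$, and satisfies $v(P)\in\ell_P\Z^d$ at every vertex. We put
\[
[v]_k:=\sup_{e=PP'}\frac{|v(P)-v(P')|}{\ell_e}.
\]
Note that $2(v(P)-v(P'))/\ell_e\in\Z^d$. Hence a bound on $[v]_k$ confines the gradients of $v\circ\pi_k$ on the holes of generation $k$ to a finite set which does not depend on $k$. On a ribbon, $v\circ\pi_k$ is an affine function of $\eta_k$ alone, and by \eqref{height} its slope is at most $2[v]_k$.

We shall glue maps in the following way. Let $f$ be Lipschitz on $\R^2$. Let $v$ be locally Lipschitz on $R_k$ with bounded gradient, and suppose that $|v-f|/\ell_\sigma$ is bounded on the triangles $\sigma\in\T_{k+1}$, uniformly in $\sigma$. Then $v-f$ tends to zero at $\partial R_k$, so replacing $f$ by $v$ in $R_k$ gives a Lipschitz map.

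\begin{lemma}\label{bump}
Let $\tau\in\T_k$ and $X\in\M^{2\times2}$, and let $\cZ$ be a family of pairwise disjoint clusters of $\T_{k+1}$. There is a $(k+1)$-integral map $b:\R^2\to\R^2$, with Lipschitz constant at most $C(1+|X|)$, which vanishes outside $U_\tau$, is constant on each cluster of $\cZ$, and has gradient $X$ on $H_\tau$.
\end{lemma}

\begin{proof}
Let $b^0(x)=\chi(x)X(x-x_0)$, where $x_0\in H_\tau$. Here $\chi$ is a cut-off function which equals $1$ on $H_\tau$, vanishes outside the $c_1\ell_\tau/2$-neighborhood of $H_\tau$, and satisfies $|\nabla\chi|\le C/\ell_\tau$. Choose one vertex in each cluster of $\cZ$. For a vertex $Q$ of $\T_{k+1}$, let $Q^*$ be the chosen vertex of the cluster containing $Q$, and let $Q^*=Q$ if there is no such cluster.

Round $b^0(Q^*)$ to a nearest point of $4\ell_{Q^*}\Z^2\subset\ell_Q\Z^2$, and call the result $b(Q)$. Interpolate affinely on the triangles, and set $b=b^0$ outside $R_k$. Since $|Q-Q^*|\le C_0\ell_Q$, we have $|b-b^0|\le C(1+|X|)\ell_\sigma$ and $|Db|\le C(1+|X|)$ on each $\sigma\in\T_{k+1}$. By Lemma \ref{geo}, $b$ vanishes at the points whose distance from the support of $\chi$ exceeds $C\ell_\tau/L$.
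\end{proof}

The next lemma adds up such modifications over all generations. Simply summing them would give unbounded gradients. Composition with $\pi_k$ moves most of the old gradient into the holes and leaves a remainder of rank one. The remainder is so small that we can afford, at every step, to flatten it on the clusters and to round it.

\begin{lemma}\label{super}
Let $\e$ be smaller than a suitable absolute constant. Let $d\ge1$, $S\ge1$ and $f_0=0$. For every $k\ge1$, let $\cZ_k$ be a family of pairwise disjoint clusters of $\T_k$, and let $g_k,f_k:\R^2\to\R^d$ be $S$-Lipschitz maps such that
\begin{enumerate}
\item[(H1)] $g_k$ is $k$-integral and vanishes outside $\bigcup\cZ_k$;
\item[(H2)] $f_k$ is $(k+1)$-integral, is affine on each hole of generation $k$, vanishes outside $\pi_k^{-1}(\bigcup\cZ_k)$, and is constant on each cluster of $\cZ_{k+1}$;
\item[(H3)] for each $Z\in\cZ_k$, either $g_k=0$ on $Z$ or $f_k=0$ on $\pi_k^{-1}(Z)$.
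\end{enumerate}
Then there are a Lipschitz map $u:\R^2\to\R^d$, affine on every hole, and matrices $Y_\tau$ such that, for $\tau\in\T_k$,
\begin{equation}\label{formula}
Du|_{H_\tau}=Df_k|_{H_\tau}+\big(Dg_k|_\tau+Df_{k-1}|_\tau+Y_\tau\big)\,D\pi_k|_{H_\tau}
\end{equation}
and the following hold.
\begin{enumerate}
\item[(i)] At most one of the four matrices $Df_k|_{H_\tau}$, $Dg_k|_\tau$, $Df_{k-1}|_\tau$, $Y_\tau$ is non-zero. The last two vanish if $\tau$ lies in a cluster of $\cZ_k$.
\item[(ii)] If $Y_\tau\ne0$, it has rank one, and its range is contained in the range of one of the matrices $Dg_j|_\sigma$, $Df_{j-1}|_\sigma$, with $j<k$ and $\sigma\in\T_j$.
\item[(iii)] The matrix $(Du-Df_k)|_{H_\tau}$ does not depend on the maps $f_j$ with $j\ge k$. It belongs to a finite set determined by $d$, $S$, $\lambda$ and $\e$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $k$-integral maps $w_k$, constant on each cluster of $\cZ_k$, starting from $w_1=0$. With $u_0=0$, we put
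\[
v_k:=w_k+g_k+f_{k-1},\qquad
u_k:=\begin{cases}v_k\circ\pi_k&\text{in }R_{k-1},\\ u_{k-1}+f_{k-1}&\text{elsewhere},\end{cases}
\qquad Y_\tau:=Dw_k|_\tau .
\]
We also construct a vector $a_e\in\Z^d$ for every edge $e=PP'$ of $\T_k$, with these properties:
\begin{equation}\label{dir}
v_k(P)-v_k(P')\in\R a_e,\qquad |a_e|\le CS,\qquad a_e=0\ \text{ if }\ v_k(P)=v_k(P'),
\end{equation}
and $a_e$ lies in the range of some $Dg_j|_\sigma$ or $Df_{j-1}|_\sigma$ with $j\le k$. For $k=1$ we take $a_e=2(g_1(P)-g_1(P'))/\ell_e$, and (i) follows from (H1)--(H3). Suppose that generation $k$ has been treated. Then $u_k$ maps $\rho_e$ into $\Lambda_e:=v_k(P)+\R a_e$, which is a line or a point.

\smallskip\noindent
{\it Definition of $w_{k+1}$.} In each cluster of $\cZ_{k+1}$ choose a vertex, and take it on a segment $I_P$ if the cluster meets one. Define $Q^*$ from these choices as in the proof of Lemma \ref{bump}. If $Q^*\in I_P$, set $w_{k+1}(Q)=v_k(P)=u_k(Q^*)$. Otherwise $Q^*$ is interior to a ribbon $\rho_e$. We then fix an endpoint $P$ of $e$, round $u_k(Q^*)$ to a nearest point of $v_k(P)+4\ell_{Q^*}\Z a_e$, and call the result $w_{k+1}(Q)$. By Lemma \ref{geo}, $4\ell_{Q^*}$ divides $\ell_P$. So in both cases
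\begin{equation}\label{round}
w_{k+1}(Q)\in\ell_Q\Z^d,\qquad |w_{k+1}(Q)-u_k(Q^*)|\le CS\ell_Q .
\end{equation}
Extend $w_{k+1}$ affinely to the triangles. It is constant on each cluster of $\cZ_{k+1}$.

We claim that $w_{k+1}(Q)\in\Lambda_e$ whenever $Q\in\rho_e$. Let $Z$ be the cluster containing $Q$, or $Z=\{Q\}$ if there is none. If $Z$ meets no segment, it lies in the interior of $\rho_e$ and the claim is clear. If $Z$ meets a segment, then, being connected, it meets a base of $\rho_e$. By Lemma \ref{geo} we get $Q^*\in I_P$ for an endpoint $P$ of $e$, and the claim follows again. Consequently
\begin{equation}\label{range}
\text{the range of }Y_\sigma\text{ is contained in }\R a_e\quad\text{for all }\sigma\in\T_{k+1},\ \sigma\subset\rho_e .
\end{equation}
This proves (ii) for generation $k+1$.

\smallskip\noindent
{\it Proof of {\rm (i)} and \eqref{dir}.} Let $\sigma\in\T_{k+1}$ and $\sigma\subset\rho_e$. If $\sigma$ lies in a cluster of $\cZ_{k+1}$, then $w_{k+1}$ and $f_k$ are constant on $\sigma$, and (i) follows from (H3). If not, then $g_{k+1}=0$ on $\sigma$ and $f_{k+1}=0$ on $H_\sigma$. Suppose that $f_k$ does not vanish on $\rho_e$. By (H2) and (H3), $e$ lies in a cluster of $\cZ_k$ on which $g_k=0$. The map $v_k$ is constant on this cluster, so $a_e=0$, and $Y_\sigma=0$ by \eqref{range}. This proves (i).

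Now let $e'=QQ'$ be an edge of $\sigma$ with $v_{k+1}(Q)\ne v_{k+1}(Q')$. By (i), $Dv_{k+1}|_\sigma$ is one of $Dg_{k+1}|_\sigma$, $Df_k|_\sigma$, $Y_\sigma$. In the first two cases take $a_{e'}=2(v_{k+1}(Q)-v_{k+1}(Q'))/\ell_{e'}$. In the third case take $a_{e'}=a_e$. Thus \eqref{dir} holds for generation $k+1$ with the same constant.

\smallskip\noindent
{\it Uniform bounds.} Let $e'=QQ'$ be any edge of $\T_{k+1}$. The segment from $Q^*$ to $(Q')^*$ lies in $R_k$, and along it $s_{k+1}$ varies by at most $C_0\ell_{e'}$. By \eqref{swap}, $\eta_k$ varies by at most $C_0\e\ell_{e'}$. On each ribbon $u_k$ depends only on $\eta_k$, with slope at most $2[v_k]_k$. Using \eqref{round}, we obtain
\[
[v_{k+1}]_{k+1}\le C_0\e\,[v_k]_k+CS .
\]
We fix $\e$ so that $C_0\e\le\frac12$. Then $[v_k]_k\le CS$ for all $k$.

Since $g_{k+1}$ vanishes on the boundary of each cluster, it is bounded by $CS\ell_\sigma$ on $\sigma$. Together with \eqref{round}, this shows that $|u_{k+1}-u_k-f_k|/\ell_\sigma$ is bounded. So each $u_k$ is Lipschitz by gluing. Its gradient is bounded by $CS$ on holes and ribbons, and it vanishes outside $R_0$. Hence the maps $u_k$ are equi-Lipschitz.

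On a hole of generation $k$ we have $u_j=u_k+f_k$ for all $j>k$, and the holes are dense in $R_0$. Therefore $u_j$ converges to a Lipschitz map $u$ which satisfies \eqref{formula}. Finally, $u-f_k=v_k\circ\pi_k$ on the holes of generation $k$, and this gives (iii).
\end{proof}

A \emph{selection} is a pair of colors $\gamma=(\gamma_0,\gamma_1)$. A triangle of $\T_k$ is \emph{selected} if it has color $\gamma_p$, where $p\equiv k$ mod $2$. Let $\cZ^\gamma_k$ be the family of the clusters $Z(\tau)$ with $\tau\in\T_k$ selected. A triangle of $\T_k$ is \emph{blocked} if it lies in one of these clusters, and \emph{free} otherwise. Since $\cN_3(\tau)\subset Z(\tau)$,
\begin{equation}\label{apart}
\cN_1(\tau)\cap\cN_1(\tau')=\emptyset\quad\text{if }\tau,\tau'\in\T_k,\ \tau\text{ is selected and }\tau'\text{ is free}.
\end{equation}
A triangle which shares an edge with a cluster of $\cZ_k^\gamma$ and is not contained in it is free, by the choice of the coloring.

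A compactly supported map has a Jacobian with zero integral. In the next lemma each free hole receives a negative Jacobian, and the resulting surplus is spread over the next generation, avoiding the blocked triangles.

\begin{lemma}\label{flow}
There are constants $N,S\ge1$ with the following property. Let $\gamma$ be a selection and let $k\ge1$. For every free $\tau\in\T_k$, let $b_\tau$ be given by Lemma \ref{bump} with $X=\operatorname{diag}(-N,1)$ and $\cZ=\cZ^\gamma_{k+1}$. Then for every edge $e$ of $\T_{k+1}$ there is an $S$-Lipschitz, $(k+1)$-integral map $h_e:\R^2\to\R^2$ such that
\begin{enumerate}
\item[(i)] $h_e$ vanishes outside $\cN_1(e)$, and $h_e\equiv0$ if $e$ is an edge of a blocked triangle;
\item[(ii)] the sum $\sum_e\det Dh_e+\sum_\tau\det Db_\tau$ vanishes on the blocked triangles of $\T_{k+1}$, and is at least $3N$ on the free ones.
\end{enumerate}
\end{lemma}

\begin{proof}
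A \emph{flow} is a real function $\Phi$ on the oriented edges of $\T_{k+1}$ with $\Phi(QQ')=-\Phi(Q'Q)$. We regard $\Phi(QQ')$ as the amount which crosses the edge from its right side to its left side. The net inflow $\partial\Phi(\sigma)$ is the sum of $\Phi$ over the edges of $\sigma$, oriented counterclockwise.

\smallskip\noindent
{\it A first flow.} For each free $\tau\in\T_k$, define on $R_k$ the function
\[
\zeta_\tau:=N\frac{|H_\tau|}{|E_\tau|}\mathbf 1_{E_\tau}-\det Db_\tau .
\]
It vanishes outside $E_\tau$ and is bounded by $CN^2$. Its integral over $R_k$ is zero, because $\det Db_\tau=-N$ on $H_\tau$ and $\int_{\R^2}\det Db_\tau=0$. Every ribbon lies in $E_\tau$ for at least one, and at most $C_0$, free triangles $\tau$. Indeed, an edge of a blocked triangle lies in $\cN_{2r+1}(\tau)$ for any free $\tau$ adjacent to its cluster.

Let $z_\tau$ be the barycenter of one of the ribbons of $E_\tau$. Every point $z\in E_\tau\cap R_k$ can be joined to $z_\tau$ by a path whose points $y$ lie in $R_k$ and satisfy
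\begin{equation}\label{john}
\dist(y,\partial R_k)\ge c|y-z| .
\end{equation}
To see this, go straight from $z$ to the barycenter of its ribbon, which is convex and contains a disc of radius $c\ell_\tau$ around that point. Then continue to $z_\tau$ along a path of length at most $C\ell_\tau$ which stays at distance $c\ell_\tau$ from the holes. Such a path exists because there are only finitely many shapes.

Fix a triangle $\sigma_\tau\in\T_{k+1}$ containing $z_\tau$. For each $\sigma\in\T_{k+1}$ contained in $E_\tau$, take the path issuing from the barycenter of $\sigma$. Among the triangles meeting this path, choose a chain from $\sigma_\tau$ to $\sigma$ without repetitions, in which consecutive triangles share an edge. Send the amount $\int_\sigma\zeta_\tau$ along this chain. Let $\Phi$ be the sum of all these flows, over all $\sigma$ and $\tau$.

By \eqref{john}, a chain can cross an edge $e$ only if its endpoint $\sigma$ lies in a disc of radius $CL\ell_e$ centered on $e$. So the sum converges absolutely, and $|\Phi(e)|\le CL^2N^2\ell_e^2$. The total amount leaving $\sigma_\tau$ is $\int\zeta_\tau=0$, so $\partial\Phi(\sigma)=\sum_\tau\int_\sigma\zeta_\tau$ for every $\sigma$. By \eqref{areas},
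\begin{equation}\label{surplus}
\partial\Phi(\sigma)+\sum_\tau\int_\sigma\det Db_\tau\ge4N|\sigma| .
\end{equation}
Round each $\Phi(e)$ to a nearest multiple of $16\ell_e^2$. This changes $\partial\Phi(\sigma)$ by at most $C|\sigma|$, with $C$ independent of $N$. We fix $N$ larger than this constant. Then \eqref{surplus} still holds with $3N$ in place of $4N$.

\smallskip\noindent
{\it Removing the flow from the clusters.} Let $Z=Z(\sigma_0)\in\cZ_{k+1}^\gamma$. All the maps $b_\tau$ are constant on $Z$, so $\partial\Phi(\sigma)>0$ for $\sigma\subset Z$. Send these amounts to a free triangle adjacent to $Z$, along chains in $\cN_{r+1}(\sigma_0)$. Now $\partial\Phi=0$ on the triangles of $Z$, and $\partial\Phi$ has not decreased elsewhere.

The set $Z$ is a connected planar complex with connected complement, so its first cohomology group vanishes. Hence there is a function $\psi$ on its vertices, equal to zero at one of them, such that $\Phi(QQ')=\psi(Q')-\psi(Q)$ on the edges of $Z$. Extend $\psi$ by zero, and subtract $\psi(Q')-\psi(Q)$ from $\Phi(QQ')$ on all edges. This does not change $\partial\Phi$, and it makes $\Phi$ vanish on the edges of $Z$.

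These operations involve a bounded number of edges, all in $\cN_{r+1}(\sigma_0)$, and all the amounts are multiples of $4\ell_{\sigma_0}^2$. We can therefore carry them out for all the clusters at once. In the end $\Phi(e)=n_e\ell_e^2$, where the integers $n_e$ are bounded independently of $e$ and $k$.

\smallskip\noindent
{\it The maps $h_e$.} Let $\phi_Q$ be the piecewise affine function which equals $1$ at the vertex $Q$ and $0$ at the other vertices. Orient each edge as $e=QQ'$. Put $h_e=\ell_e(2n_e\phi_Q,\phi_{Q'})$ if $n_e\ne0$, and $h_e=0$ otherwise. The Jacobian of $(\phi_Q,\phi_{Q'})$ has integral $\frac12$ on the triangle to the left of $e$ and $-\frac12$ on the triangle to the right, and it vanishes elsewhere. Hence $\sum_e\int_\sigma\det Dh_e=\partial\Phi(\sigma)$. All the Jacobians are constant on $\sigma$, so (ii) follows.
\end{proof}

\section{Proofs of the main results}\label{mr}

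\begin{proof}[{\bf Proof of Theorem \ref{grad}}]
The map $u$ will be a long list of $\R^2$-valued maps, which we call blocks. Here is the idea behind their choice.

Let $\nu$ commute with the minors. Suppose that two blocks never have non-zero gradients on the same hole. Their mixed minors vanish on $K$, and so also at the barycenter of $\nu$. The barycenter has only two columns, so the Jacobian of one of the two blocks must have zero mean. This forces all the Jacobians with non-zero mean to come from triangles close to a single color, one for each parity. But Lemma \ref{flow} gives Jacobians which avoid these colors and whose sum is positive on the free holes. Hence $\nu$ lives on the blocked holes. These are so sparse that we can prescribe on them the gradient of one more block. We use this block to record the whole value of $Du$ as a multiple of the identity. On such matrices the determinant is strictly convex, and $\nu$ must be a Dirac mass.

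\smallskip\noindent
{\it Step 1. Splitting the Jacobians.} For each selection $\gamma$, take the maps $b_\tau$ and $h_e$ of Lemma \ref{flow}, and put $h_e=0$ for the edges of $\T_1$. Assign each edge to one of its two triangles, and give the edges assigned to a triangle distinct numbers in $\{1,2,3\}$.

An \emph{index} is a quadruple $\alpha=(\gamma,p,\kappa,i)$, consisting of a selection $\gamma$, a parity $p\in\{0,1\}$, a color $\kappa$ and a number $i\in\{0,1,2,3\}$. We say that $\alpha$ belongs to $\gamma$. If $k\equiv p$ mod $2$, let $\T^\alpha_k$ be the set of the triangles of $\T_k$ which have color $\kappa$ and are free for $\gamma$. Otherwise let $\T_k^\alpha=\emptyset$. Put
\[
\cZ_k^\alpha:=\{\cN_1(\tau):\tau\in\T_k^\alpha\}.
\]
If $i=0$, let $g_k^\alpha=0$ and $f_k^\alpha=\sum_{\tau\in\T_k^\alpha}b_\tau$. If $i\ge1$, let $f_k^\alpha=0$, and let $g_k^\alpha$ be the sum of the maps $h_e$, where $e$ is the edge number $i$ of a triangle of $\T_k^\alpha$. In both cases the terms of the sum have disjoint supports. With $f_0^\alpha=0$, define for $\tau\in\T_k$
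\[
j_\alpha(\tau):=\det Df_k^\alpha|_{H_\tau}+\frac{|\tau|}{|H_\tau|}\Big(\det Dg_k^\alpha|_\tau+\det Df_{k-1}^\alpha|_\tau\Big).
\]
Each non-zero $b_\tau$ or $h_e$ occurs for exactly one index belonging to $\gamma$. By Lemma \ref{flow} and \eqref{areas}, for $k\ge2$ and $\tau\in\T_k$ we have
\begin{equation}\label{pos}
\sum_{\alpha\text{ belongs to }\gamma}j_\alpha(\tau)\quad
\begin{cases}
=0&\text{if }\tau\text{ is blocked for }\gamma,\\
\ge-N+\frac23\cdot3N=N&\text{if }\tau\text{ is free for }\gamma.
\end{cases}
\end{equation}

\smallskip\noindent
{\it Step 2. The first two families of blocks.} Let $\alpha$ belong to $\gamma$. Apply Lemma \ref{super} to $g_k^\alpha$ and $f_k^\alpha$, with
\[
\cZ_k=\cZ_k^\alpha\cup\{\cN_1(\tau):\tau\in\T_k\text{ is selected by }\gamma\}.
\]
These clusters are disjoint by \eqref{apart}. If $f_k^\alpha\ne0$, then $\cZ_{k+1}^\alpha$ is empty and $f_k^\alpha$ is constant on each cluster of $\cZ_{k+1}^\gamma$, so (H2) holds. Call the resulting block $y^\alpha$. Since $\det D\pi_k=|\tau|/|H_\tau|$ on $H_\tau$, formula \eqref{formula} and properties (i) and (ii) give
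\begin{equation}\label{first}
\det Dy^\alpha=j_\alpha(\tau)\ \text{ on every }H_\tau,\qquad Dy^\alpha=0\ \text{ on }H_\tau\text{ if }\tau\text{ is selected by }\gamma .
\end{equation}

Next, call two indices $\alpha=(\gamma,p,\kappa,i)$ and $\beta=(\gamma',p,\kappa',i')$ of the same parity an \emph{admissible pair} if $\gamma_p=\kappa'$. In this case the triangles of $\T_k^\beta$ are selected by $\gamma$, while those of $\T_k^\alpha$ are free for $\gamma$. So the clusters of $\cZ_k:=\cZ_k^\alpha\cup\cZ_k^\beta$ are disjoint, and there are none when $k\not\equiv p$. Apply Lemma \ref{super} with $d=4$ to $(g_k^\alpha,g_k^\beta)$ and $(f_k^\alpha,f_k^\beta)$. We obtain two blocks $y^{\alpha\beta}$ and $\hat y^{\alpha\beta}$.

On each triangle or hole, the gradients of the data have range in $\R^2\times\{0\}$ or in $\{0\}\times\R^2$. By (ii) the same is true of each $Y_\tau$. Hence, by (i), on every hole $H_\tau$
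\begin{equation}\label{second}
\det Dy^{\alpha\beta}=j_\alpha(\tau),\qquad \det D\hat y^{\alpha\beta}=j_\beta(\tau),\qquad Dy^{\alpha\beta}=0\ \text{ or }\ D\hat y^{\alpha\beta}=0 .
\end{equation}
By (iii), all the blocks of this step have finitely many gradients on the holes.

\smallskip\noindent
{\it Step 3. The recording blocks.} Suppose that a number $q(\tau)\in(0,1]$ is given for every triangle. For each selection $\gamma$, let $\cZ_k=\{\cN_1(Z):Z\in\cZ_k^\gamma\}$ and $g_k=0$. Let $f_k$ be the sum, over the blocked $\tau\in\T_k$, of the maps given by Lemma \ref{bump} with $X=q(\tau)I$ and $\cZ=\cZ_{k+1}$. The Lipschitz constant of $f_k$ is bounded independently of the numbers $q(\tau)$. Lemma \ref{super} yields a block $z^\gamma$ such that
\begin{equation}\label{third}
Dz^\gamma=q(\tau)I\ \text{ on }H_\tau\quad\text{if }\tau\text{ is blocked for }\gamma .
\end{equation}
If $\tau\in\T_k$ is free, then $f_k=0$ on $H_\tau$. By (iii), $Dz^\gamma|_{H_\tau}$ then depends only on the values of $q$ in the earlier generations, and it lies in a finite set which does not depend on $q$.

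Define the \emph{label} of $\tau$ as the following list:
\begin{itemize}
\item the gradients on $H_\tau$ of all the blocks of Step 2;
\item the set of the selections for which $\tau$ is blocked;
\item the matrices $Dz^\gamma|_{H_\tau}$, for the selections $\gamma$ for which $\tau$ is free.
\end{itemize}
All labels lie in a finite set which does not depend on $q$. Fix an injective map $\iota$ from this set into $(0,1]$. The labels of generation $k$ involve only the values of $q$ in the earlier generations. We can therefore define $q$, by induction on the generation, through
\[
q(\tau):=\iota(\text{label of }\tau).
\]

Let $u:\R^2\to\R^m$ be the list of all the blocks $y^\alpha$, $y^{\alpha\beta}$, $\hat y^{\alpha\beta}$ and $z^\gamma$. The integer $m$ depends only on the number of colors. By \eqref{third}, the label of $\tau$ determines $Du|_{H_\tau}$. Hence
\begin{equation}\label{code}
q(\tau)=q(\tau')\quad\Longrightarrow\quad Du|_{H_\tau}=Du|_{H_{\tau'}},
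\end{equation}
and the set
\[
K:=\{Du|_{H_\tau}:\ \tau\in\T_k,\ k\ge2\}
\]
is finite. For each $A\in K$, fix a triangle $\tau_A$ of generation at least $2$ with $Du=A$ on $H_{\tau_A}$. For $X\in\M^{m\times2}$ and a block $y$, we write $X[y]$ for the $2\times2$ submatrix formed by the rows of $X$ which correspond to $y$.

\smallskip\noindent
{\it Step 4. Proof of {\rm (b)}.} Let $\nu$ be a probability measure on $K$ which commutes with the minors. Let $F$ be its barycenter, and put $\bar\jmath_\alpha=\int j_\alpha(\tau_A)\,d\nu(A)$. We claim that
\begin{equation}\label{excl}
\bar\jmath_\alpha\,\bar\jmath_\beta=0\quad\text{for every admissible pair }(\alpha,\beta).
\end{equation}
By \eqref{second}, $\det F[y^{\alpha\beta}]=\bar\jmath_\alpha$ and $\det F[\hat y^{\alpha\beta}]=\bar\jmath_\beta$. The minors formed by one row from each of these two blocks vanish on $K$, and hence at $F$. So every row of $F[y^{\alpha\beta}]$ is parallel to every row of $F[\hat y^{\alpha\beta}]$. If the second matrix is invertible, the first is zero. This proves \eqref{excl}.

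We now choose a selection $\gamma$. If some index $\beta$ of parity $p$ has $\bar\jmath_\beta\ne0$, let $\gamma_p$ be the color of one such index. Otherwise let $\gamma_p$ be any color. By \eqref{excl}, $\bar\jmath_\alpha=0$ for every $\alpha$ belonging to $\gamma$. Summing over these indices and using \eqref{pos}, we find that $\tau_A$ is blocked for every $A$ in the support of $\nu$. By \eqref{third},
\[
\int q(\tau_A)^2\,d\nu(A)=\int\det A[z^\gamma]\,d\nu(A)=\det F[z^\gamma]=\Big(\int q(\tau_A)\,d\nu(A)\Big)^2 .
\]
Thus $q(\tau_A)$ is constant on the support of $\nu$. By \eqref{code}, $\nu$ is a Dirac mass.

\smallskip\noindent
{\it Step 5. Proof of {\rm (c)}.} Given $A\in K$, choose $\gamma$ so that $\tau_A$ is selected. For $\mu>0$ set
\[
\omega_A(X):=\mu\sum_{\alpha\text{ belongs to }\gamma}\det X[y^\alpha]+\det X[z^\gamma].
\]
By \eqref{first}, $A[y^\alpha]=0$ for these indices. So at $X=A'-A$ the sum over $\alpha$ equals $\sum_\alpha j_\alpha(\tau_{A'})$. Let $A'\ne A$. If $\tau_{A'}$ is blocked, then \eqref{pos}, \eqref{third} and \eqref{code} give
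\[
\omega_A(A'-A)=\big(q(\tau_{A'})-q(\tau_A)\big)^2>0 .
\]
If $\tau_{A'}$ is free, the sum is at least $N$, and $\omega_A(A'-A)>0$ for large $\mu$.

\smallskip\noindent
{\it Step 6. Proof of {\rm (a)}.} For every ribbon $\rho_e$, let $D_e$ be the closed disc of radius $c\ell_e$ centered at its barycenter. We take $c$ so small that the concentric disc of twice this radius lies in the interior of $\rho_e$. Fix an edge $e_1$ of $\T_1$, and let $D$ be the open disc concentric with $D_{e_1}$ and of twice its radius. Since $D\subset R_1$, the holes of generation at least $2$ cover almost all of $D$. Hence $Du\in K$ a.e. in $D$.

Every $x\in D\cap\bigcap_kR_k$ is a singular point. Indeed, $x$ lies in triangles $\tau_k\in\T_k$, and $\ell_{\tau_k}\to0$ by Lemma \ref{geo}. Choose $\gamma$ so that $\tau_k$ is selected. Then $\cN_{r+1}(\tau_k)$ contains both blocked and free triangles, and by \eqref{pos} and \eqref{first} the gradient of $u$ takes different values on their holes. So $Du$ takes at least two values in every neighborhood of $x$. Since $K$ is finite, $u$ is not $C^1$ near $x$.

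It remains to estimate the dimension. The triangles $\sigma$ of the next generation which meet $D_e$ satisfy $c\ell_e/L\le\ell_\sigma\le C\ell_e/L$. Hence $D_e$ contains finitely many disjoint discs $D_{e'}$ of the next generation, whose radii are at most $C_1/L$ times that of $D_e$, and which cover at least a fraction $c_2$ of $D_e$. The constants $C_1$ and $c_2$ do not depend on $L$. Starting from $D_{e_1}$ and iterating, we obtain a compact set $E\subset D\cap\bigcap_kR_k$.

Put a unit mass on $D_{e_1}$, and at each step divide the mass of a disc among its subdiscs in proportion to their areas. After $k$ steps the discs have diameter at most $(C_1/L)^k$, and each has mass at most $c_2^{-k}/|D_{e_1}|$ times its area. So the limit measure on $E$ gives mass at most $4\pi c_2^{-k}\varrho^2/|D_{e_1}|$ to any disc of radius $\varrho\ge(C_1/L)^k$. By the mass distribution principle,
\[
\dim_{\mathcal H}\Sigma_u\ge\dim_{\mathcal H}E\ge2-\frac{\log(1/c_2)}{\log(L/C_1)} .
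\]
This is larger than $2-\delta$ when $L$ is large.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{main}}]
Take $K_0\subset\M^{m_0\times2}$, $D$ and $u$ from Theorem \ref{grad}, with $\delta=1$. Let $m=m_0(2n-3)$, and let $\mathbf e_1,\dots,\mathbf e_n$ be the standard basis of $\R^n$. For $X\in\M^{m_0\times2}$, let $T(X)\in\M^{m\times n}$ be the matrix with rows
\[
X_{a2}\mathbf e_1-X_{a1}\mathbf e_2\quad(1\le a\le m_0),\qquad X_{ai}\,\mathbf e_l\quad(1\le a\le m_0,\ i=1,2,\ 3\le l\le n).
\]
If $X$ has rank $2$, then $T(X)$ has rank $n$. By (c), the differences of distinct elements of $K_0$ have rank $2$. So those of $K:=T(K_0)$ have rank $n$.

After a translation and a dilation, we may assume that $\Om\subset D\times\R^{n-2}$ and that $\Om$ meets $\Sigma_u\times\R^{n-2}$. Then $B(x)=T(Du(x_1,x_2))$ is a non-constant solution of \eqref{pb1}.

Now let $\{B_h\}$ be bounded in $L^\infty$ and satisfy \eqref{pb2}. Replacing $B_h(x)$ by a nearest point of $K$ changes $B_h$ by a sequence tending to zero in $L^2$. So we may assume that $B_h=T(X^h)$, where $X^h$ takes values in $K_0$. By \eqref{pb2}, the divergence of $X^h_{a2}\mathbf e_1-X^h_{a1}\mathbf e_2$ and the curl of $X^h_{b1}\mathbf e_1+X^h_{b2}\mathbf e_2$ tend to zero in $W^{-1,2}$, for all $a$ and $b$.

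Pass to a subsequence along which the characteristic functions of the sets $\{X^h=A\}$ converge weakly$^*$ to functions $\theta_A$. The div-curl lemma \cite{Mu} states that if two sequences of vector fields converge weakly in $L^2$, the first with divergences and the second with curls precompact in $W^{-1,2}$, then their scalar product converges in distributions to the product of the limits. Here these products are the minors of $X^h$. Hence, for a.e. $x$, the measure $\sum_A\theta_A(x)\delta_A$ commutes with the minors. By (b), each $\theta_A$ is a characteristic function. Characteristic functions which converge weakly to a characteristic function converge in $L^1$. Therefore $B_h$ converges in measure.
\end{proof}

\section{Singular minimizers}

We now build an integrand whose zero set is $K$. The use of null Lagrangians to fit an integrand to a given set of gradients goes back to \v Sver\'ak and Yan \cite{SY}. Recall that a function of $X$ is polyconvex if it is a convex function of $X$ and its minors. This class contains the convex functions, and it is closed under translations, finite maxima, sums and averages (see \cite{Da}).

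\begin{lemma}\label{integrand}
Let $K\subset\M^{m\times2}$ be a finite set with properties {\rm (b)} and {\rm (c)} of Theorem \ref{grad}. Then there is a real analytic function $W\ge0$ on $\M^{m\times2}$ whose zero set is $K$, such that $D^2W$ is bounded and $W(X)-\frac12|X|^2$ is polyconvex.
\end{lemma}

\begin{proof}
We first obtain a smooth function as a regularized maximum of functions of three kinds. Each of them is the sum of $|X|^2$ and a polyconvex function.

Let $A\in K$. Multiplying $\omega_A$ by a constant, we may assume that $\omega_A(A'-A)>|A'-A|^2+1$ for all $A'\in K\setminus\{A\}$. Choose $\mu$ with $|\omega_A(Y)|\le\mu|Y|^2$. Let $\psi_1$ be a smooth, convex, Lipschitz function which equals $\mu|Y|^2$ for $|Y|\le1$. For small $t>0$, the function $\psi(Y)=t^2\psi_1(Y/t)$ is at most $1$ on $K-K$. Put
\[
W_A(X):=|X-A|^2+\psi(X-A)-\omega_A(X-A).
\]
Then $W_A<0$ on $K\setminus\{A\}$. On a small open ball $V_A$ centered at $A$, the function $W_A$ is a quadratic form in $X-A$, and $W_A(X)\ge|X-A|^2$.

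Let $F\notin K$. By (b), the point $(F,M(F))$ is not in the convex hull of the points $(A,M(A))$, $A\in K$. So some affine function of $(X,M(X))$ is positive at $F$ and negative on $K$. Adding a large multiple of it to $|X|^2$, we get a function $W_F$ with the same two properties.

Choose $R$ with $K\subset\{|X|<R\}$. Cover the compact set $\{|X|\le2R\}\setminus\bigcup_AV_A$ by finitely many of the sets $\{W_F>0\}$. Finally, let $W_\infty(X)=\mu'(|X|^2-R^2)$. We take $\mu'\ge1$ so large that, for $|X|\ge2R$, this function exceeds all the functions $W_A$ and the chosen $W_F$ by at least $1$.

List all these functions as $W_1,\dots,W_l$. Their maximum is positive outside $K$. At $A\in K$ the function $W_A$ vanishes and all the others are negative. Let $\chi$ be an even mollifier on $\R$ with small support, and set
\[
W^0(X):=\int_{\R^l}\max_i\big(W_i(X)-t_i\big)\,\chi(t_1)\cdots\chi(t_l)\,dt .
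\]
This function is smooth, and $W^0\ge\max_iW_i$ by Jensen's inequality. It equals $W_A$ near each $A\in K$, and it equals $W_\infty$ for $|X|\ge2R$. Moreover $W^0-|X|^2$ is polyconvex.

To obtain an analytic function, let $W^t$ be the convolution of $W^0$ with the heat kernel at time $t$. Since $W^0-W_\infty$ is smooth with compact support, $W^t$ is real analytic, and $W^t-W^0\to0$ uniformly with its first two derivatives as $t\to0$. The function $W^t-|X|^2$ is polyconvex.

The set $K$ is finite, and $W^0$ and $DW^0$ vanish on it. By polynomial interpolation there are polynomials $p_t$ of fixed degree, with coefficients tending to zero, such that
\[
W(X):=W^t(X)-e^{-|X|^2}p_t(X)
\]
vanishes on $K$ together with its gradient. For small $t$ the function $\frac12|X|^2-e^{-|X|^2}p_t(X)$ is convex, so $W-\frac12|X|^2$ is polyconvex. The Hessian of $W^0$ is positive definite on fixed balls around the points of $K$, and outside these balls $W^0$ is bounded below by a positive constant. For small $t$ the same holds for $W$. Hence $W>0$ outside $K$.
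\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{mini}}]
Take $K$, $D$ and $u$ from Theorem \ref{grad}, and $W$ from Lemma \ref{integrand}. Since $W\ge0$ and $W(Du)=0$ a.e., the map $u$ is a global minimizer of $\int_DW(Dv)\,dx$. This settles the case $n=2$.

For $n\ge3$, write $X=(X',X'')$, where $X'$ consists of the first two columns, and use the integrand $W(X')+|X''|^2$. The map $x\mapsto u(x_1,x_2)$ has zero energy on $D\times(0,1)^{n-2}$. Its singular set is $\Sigma_u\times(0,1)^{n-2}$, which has dimension larger than $n-\delta$.
\end{proof}

\end{document}
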